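\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\la{\langle}
\def\ra{\rangle}
\def\inter{{\rm int\,}}
\def\Def{\stackrel{\mathrm{def}}{=}}
\def\cL{{\cal L}}
\def\cF{{\cal F}}
\def\cK{{\cal K}}

\title{Exact Order of Complexity of Infeasible-Start\\ Conic Optimization with a Barrier Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an absolute constant, how many evaluations of a $\nu$-self-concordant barrier and of its conjugate are needed to solve a primal-dual pair of conic problems from an arbitrary interior point. The answer is $\Theta(1+\sqrt{\nu\rho}+\sqrt{\nu}\rho)$, where $\rho\ge0$ is a logarithmic measure of the distance from the starting point to the strictly feasible $\epsilon$-solutions. The upper bound is attained by a short-step scheme for Nesterov's recent infeasible-start formulation, and its output satisfies the linear constraints exactly. The lower bound holds for all $\rho\ge 0$, all $\nu$ above an absolute constant, and all methods, including randomized ones and those using derivatives of every order. In particular, the classical estimate $O(\sqrt\nu\ln\frac{\nu}{\epsilon})$ is optimal for black-box barriers, even if the method starts on the central path.
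\end{abstract}

\noindent{\bf Keywords:} Conic Optimization, Interior-Point Methods, Self-Concordant Barriers, Infeasible Start, Hot Start, Lower Complexity Bounds.

\section{Introduction}

\noindent{\bf Motivation.}
Let $K$ be a proper cone with a logarithmically homogeneous self-concordant barrier $F$ of parameter $\nu$. We study the pair of problems
\begin{equation}\label{PD}
f^*=\min_{x\in K}\{\la c,x\ra:\ Ax=b\}=\max_{s\in K^*,\,y}\{\la b,y\ra:\ s+A^*y=c\}.
\end{equation}
Throughout, both problems are strictly feasible and $A$ has full row rank.

Nesterov \cite{N26} reduced the search for a strictly feasible pair with duality gap $\epsilon$ to the minimization of one barrier, built from an arbitrary interior starting point. His Theorem~2 shows that the Damped Newton Method reaches the region of quadratic convergence in $O(\nu\ln\frac{\sigma\nu}{\epsilon})$ steps (for $\epsilon\le\nu/2$). Here $\sigma\ge1$ compares the reference points with the central point $(x(1),s(1))$. In Section~6 of \cite{N26}, a path-following scheme replaces the factor $\nu$ by $\sqrt\nu$. The argument of the logarithm in that estimate exceeds $\sigma\nu^3/\epsilon$, and it also involves a centrality measure of the reference points.

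This leaves two questions. First, neither estimate becomes small when the starting point approaches an $\epsilon$-solution. What is a hot start really worth? Second, the order $\sqrt\nu\ln\frac1\epsilon$ is shared by the feasible methods \cite{NN} and the homogeneous embeddings \cite{YTM,NTY}. Can some other way of using the barrier do better?

We answer both questions by one formula. In Section~\ref{sc-Form} we define a measure $\rho\ge0$ of the starting point. It is at most $2d$ if some $\epsilon$-solution is within a factor $e^{d}$ of this point in the order of the cones. For $\epsilon\le\nu$ it never exceeds $\ln(\sigma^2\nu^2/\epsilon)$. Let $N(\nu,\rho)$ be the worst-case number of evaluations of $F$ and of its dual barrier $F_*$ required by the best method. Our main result, Theorem~\ref{th-Main}, is
\begin{equation}\label{main}
\boxed{\ C^{-1}\sqrt\nu\,(\sqrt\rho+\rho)-1\ \le\ N(\nu,\rho)\ \le\ 2+11\sqrt{2\nu+1}\,(\sqrt\rho+\rho)\ }
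\end{equation}
for all $\nu\ge\nu_0$ and $\rho\ge0$, where $C$ and $\nu_0$ are absolute constants.

Let us place this among earlier results. For the upper bound we use the auxiliary problem and the path of \cite{N26}; our contribution is the estimate. Counting steps by the Riemannian length of a path goes back to \cite{NT,NN08}. Our use of the Cauchy--Schwarz inequality along the path is close to \cite{NN08,DN}. Recovering a dual feasible point from a Newton system is a standard device. Other approaches to hot start can be found in \cite{YW,SAY,CGJ}.

The lower bound is the main novelty. The lower bounds for interior-point methods known to us restrict the way the method moves. They concern short steps in the Riemannian metric \cite{NT}, particular long-step schemes \cite{TY}, or trajectories staying near the central path \cite{DTZ,ABGJ,AGV,ZLY}. Ours restricts only the information available to the method. Such bounds are classical for functions that are smooth in a fixed norm \cite{NY,LN,ASS}, and we borrow several tools from that theory. These are chain functions in a hidden orthonormal basis, links that are uninformative near the origin, random rotations, and the separation of odd and even links (see \cite{WS,CDHS}). What we add is a chain of arbitrary length $J$ that loses accuracy only at the rate $e^{-O(J/T)}$ and still admits a barrier of parameter $O(T^2)$, independent of $J$.

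\medskip\noindent{\bf Contents.}
Section~\ref{sc-Not} collects the facts we use. In Section~\ref{sc-Form} we recall the formulation of \cite{N26} and introduce $\rho$. The upper bound is proved in Section~\ref{sc-Short}. In Section~\ref{sc-Cone} we construct the difficult cones, and in Section~\ref{sc-Low} we prove the lower bound. Section~\ref{sc-Conc} discusses the scope of the results. The Appendix contains the estimates for one link of the chain.

\section{Notations and Generalities}\label{sc-Not}

The letter $C$ denotes positive absolute constants, which may change from line to line. Constants with a subscript are absolute and fixed. We write $x\preceq x'$ if $x'-x$ belongs to the relevant cone.

The following facts can be found in \cite{NN} and \cite[Chapter 5]{LN}. A closed convex function $f$ with open domain is \emph{self-concordant} if $|D^3f(w)[h]^3|\le2\|h\|_w^3$, where $\|h\|_w^2=D^2f(w)[h]^2$. It is a \emph{$\nu$-barrier} if, in addition, $|Df(w)[h]|\le\sqrt\nu\|h\|_w$. If $\|w'-w\|_w<1$, then $w'$ belongs to the domain and
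\begin{equation}\label{Dikin}
\nabla^2f(w')\preceq(1-\|w'-w\|_w)^{-2}\,\nabla^2f(w).
\end{equation}
Let $\lambda(w)$ be the Newton decrement, $w_+$ the result of a full Newton step, and $w_*$ the minimizer. If $\lambda=\lambda(w)<1$, then
\begin{equation}\label{Newton}
\|w_*-w\|_w\le\frac{\lambda}{1-\lambda},\qquad \lambda(w_+)\le\Big(\frac{\lambda}{1-\lambda}\Big)^2 .
\end{equation}
For any $\lambda$, a damped Newton step decreases $f$ by at least $\lambda-\ln(1+\lambda)$.

A $\nu$-barrier $F$ for a proper cone $K$ is \emph{$\nu$-regular} if $F(tx)=F(x)-\nu\ln t$. In this case $F_*(s)=\max_x[-\la s,x\ra-F(x)]$ is $\nu$-regular for $K^*$. The maps $-\nabla F$ and $-\nabla F_*$ are mutually inverse bijections between $\inter K$ and $\inter K^*$, and
\begin{equation}\label{Hom}
\la\nabla F(x),x\ra=-\nu,\qquad \nabla^2F_*(-\nabla F(x))=[\nabla^2F(x)]^{-1}.
\end{equation}
For $s\in\inter K^*$ and $s'\in K^*$ we have $\|s'\|_s\le\la s',-\nabla F_*(s)\ra$. Since the unit Dikin ellipsoid lies in the cone, this gives
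\begin{equation}\label{Rec}
s'\preceq\la s',-\nabla F_*(s)\ra\, s .
\end{equation}
The same holds for $K$ and $F$. The central point $(x(1),s(1),y(1))$ of \eqref{PD} is the feasible triple with $s(1)=-\nabla F(x(1))$. Its duality gap is $\nu$.

We also use the conic hull theorem \cite[Proposition 5.1.4]{NN}. If $B$ is a $\vartheta$-barrier for a closed convex set $Q$ with nonempty interior and without straight lines, then
\begin{equation}\label{Hull}
400\,[\,B(v/r)-2\vartheta\ln r\,]
\end{equation}
is an $800\vartheta$-regular barrier for the closure of $\{(v,r):r>0,\ v/r\in Q\}$.

Finally, let $V(v)=L(p(v),v)$, where $L$ is smooth and $p(v)$ is a nondegenerate stationary point of $L(\cdot,v)$. With $\dot p=Dp(v)[\dot v]$, we have
\begin{equation}\label{Env}
D^iV(v)[\dot v]^i=D^iL(p(v),v)[(\dot p,\dot v)]^i,\qquad i=1,2,3.
\end{equation}
Indeed, along a straight line in $v$, the remaining terms of the chain rule contain either $L_p$ or its derivative along the curve, and both vanish.

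\section{Infeasible-Start Formulation and its Condition Measure}\label{sc-Form}

Fix $\epsilon>0$. Let $\cF_\epsilon$ be the set of strictly feasible triples $(x,s,y)$ of \eqref{PD} with $\la c,x\ra-\la b,y\ra=\epsilon$. It is nonempty, since it contains a point of the central path. We are given arbitrary points $\tilde x\in\inter K$ and $\tilde s\in\inter K^*$. As in \cite{N26}, the reference points are $\bar x=-\nabla F_*(\tilde s)$ and $\bar s=-\nabla F(\tilde x)$.

On the cone $\cK=K\times K^*\times\R_+$, consider the regular barrier
\[
\Psi(w)=F(w_x)+F_*(w_s)-\ln w_0
\]
with parameter $\bar\nu=2\nu+1$. Put $\bar w=(\bar x,\bar s,1)$ and $\tilde z=(\tilde s,\tilde x,1)=-\nabla\Psi(\bar w)$. The auxiliary problem of \cite{N26} is
\begin{equation}\label{Aux}
\Psi_{\min}=\min_{w\in\bar w+\cL}\Psi(w),\qquad
\cL=\big\{(x,\ \tau c-A^*y,\ \la b,y\ra-\la c,x\ra-\epsilon\tau):\ Ax=\tau b\big\}.
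\end{equation}
A vector $(s,x,t)$ belongs to $\cL^\perp$ if and only if there is a multiplier $y$ with $Ax=tb$, $s+A^*y=tc$ and $\la c,x\ra-\la b,y\ra=t\epsilon$. Hence
\begin{equation}\label{Perp}
\cL^\perp\cap\inter\cK^*=\{t\,(s,x,1):\ t>0,\ (x,s,y)\in\cF_\epsilon\}.
\end{equation}
For $z$ in this set, $\la z,w\ra$ is constant on $\bar w+\cL$. Thus the feasible set of \eqref{Aux} is bounded.

We define the \emph{condition measure} of the starting point by
\begin{equation}\label{rho}
\rho\Def\ln\,\inf_z\Big\{\tfrac1{\bar\nu}\la z,\bar w\ra:\ z\in\cL^\perp,\ z\succeq\tilde z\Big\}.
\end{equation}
It is finite by \eqref{Perp}, and nonnegative since $\la\tilde z,\bar w\ra=\bar\nu$. Let $\sigma\ge1$ be the parameter of \cite{N26}, that is, the least number for which
\[
\sigma^{-1}\bar x\preceq x(1)\preceq\sigma\bar x,\qquad \sigma^{-1}\bar s\preceq s(1)\preceq\sigma\bar s .
\]

\begin{lemma}\label{lm-rho}
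\emph{(a)} If some $(x,s,y)\in\cF_\epsilon$ satisfies $e^{-d}\tilde x\preceq x\preceq e^d\tilde x$ and $e^{-d}\tilde s\preceq s\preceq e^d\tilde s$, then $\rho\le2d$.

\emph{(b)} If $\epsilon\le\nu$, then $\rho\le\ln(\sigma^2\nu^2/\epsilon)$. If also $\tilde s=-\nabla F(\tilde x)$, then $\rho\le\ln(\sigma^2\nu/\epsilon)$.
\end{lemma}
\begin{proof}
For (a), the point $z=e^d(s,x,1)$ satisfies $\tilde z\preceq z\preceq e^{2d}\tilde z$.

For (b), let $(x^*,s^*)$ be optimal. For $\alpha\in(0,1]$ put
\begin{equation}\label{mix}
(x_\alpha,s_\alpha)=\alpha\,(x(1),s(1))+(1-\alpha)(x^*,s^*).
\end{equation}
This pair is strictly feasible and has gap $\alpha\nu$. Since $\la s_\alpha-s(1),x_\alpha-x(1)\ra=0$,
\begin{equation}\label{mix2}
\la s(1),x_\alpha\ra+\la s_\alpha,x(1)\ra=(1+\alpha)\nu\le2\nu .
\end{equation}
Therefore $\la(s_\alpha,x_\alpha,1),\bar w\ra\le\sigma\bar\nu$. Suppose that $\tilde x\preceq\sigma'x(1)$ and $\tilde s\preceq\sigma's(1)$ with $\sigma'\ge1$. For $\alpha=\epsilon/\nu$, the point $\frac{\sigma'}{\alpha}(s_\alpha,x_\alpha,1)$ is admissible in \eqref{rho}, so $e^\rho\le\sigma\sigma'\nu/\epsilon$.

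If $\tilde s=-\nabla F(\tilde x)$, then $(\bar x,\bar s)=(\tilde x,\tilde s)$ and we can take $\sigma'=\sigma$. In general, $\la\tilde s,x(1)\ra\le\sigma\la\tilde s,\bar x\ra=\sigma\nu$, and likewise $\la s(1),\tilde x\ra\le\sigma\nu$. By \eqref{Rec}, we can take $\sigma'=\sigma\nu$.
\end{proof}

\section{Short-Step Scheme with Hot Start}\label{sc-Short}

Denote by $|z|_w=\max\{\la z,h\ra:h\in\cL,\ \|h\|_w\le1\}$ the restricted dual norm defined by $\Psi$. We follow the path
\[
w(\theta)=\arg\min_{w\in\bar w+\cL}\{\Psi(w)+\theta\la\tilde z,w\ra\},\qquad0\le\theta\le1,
\]
which joins $w(1)=\bar w$ to the solution $w(0)$ of \eqref{Aux}. Starting from $w_0=\bar w$ and $\theta_0=1$, with $\gamma=\frac5{36}$, we iterate
\begin{equation}\label{Method}
\boxed{\begin{aligned}
&\theta_{k+1}=\big(\theta_k-\gamma/|\tilde z|_{w_k}\big)_+,\\
&h_k=\arg\min_{h\in\cL}\big\{\la\nabla\Psi(w_k)+\theta_{k+1}\tilde z,h\ra+\tfrac12\|h\|_{w_k}^2\big\},\qquad w_{k+1}=w_k+h_k,\\
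&\text{if }\theta_{k+1}=0,\text{ stop and return }z=-\nabla\Psi(w_k)-\nabla^2\Psi(w_k)h_k .
\end{aligned}}
\end{equation}
If $|\tilde z|_{w_k}=0$, we set $\theta_{k+1}=0$. The method does not need to know $\rho$.

\begin{theorem}\label{th-Up}
Method \eqref{Method} stops after at most
\[
1+11\sqrt{\bar\nu}\,(\sqrt\rho+\rho)
\]
iterations. Its output has the form $z=t(s,x,1)$ with $t>0$ and $(x,s,y)\in\cF_\epsilon$.

Moreover, $\Psi(\bar w)-\Psi_{\min}\le2\bar\nu\rho$. Hence the Damped Newton Method for \eqref{Aux}, started at $\bar w$, makes at most $22\bar\nu\rho$ steps with decrement $\lambda\ge\frac12$.
\end{theorem}
\begin{proof}
Let $n(\theta)=|\tilde z|_{w(\theta)}$. The optimality condition $\nabla\Psi(w(\theta))+\theta\tilde z\in\cL^\perp$ and its derivative in $\theta$ give
\[
\theta n(\theta)\le\sqrt{\bar\nu},\qquad \frac{d}{d\theta}\la\tilde z,w(\theta)\ra=-n^2(\theta),\qquad\frac d{d\theta}\Psi(w(\theta))=\theta n^2(\theta).
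\]
For any $z$ admissible in \eqref{rho}, we have $\la\tilde z,w(0)\ra\le\la z,w(0)\ra=\la z,\bar w\ra$. Therefore
\[
\int_0^1n^2(\theta)\,d\theta=\la\tilde z,w(0)\ra-\bar\nu\le\bar\nu(e^\rho-1).
\]
We use this bound on $[0,e^{-\rho}]$ and the bound $n(\theta)\le\sqrt{\bar\nu}/\theta$ on $[e^{-\rho},1]$. By the Cauchy--Schwarz inequality and $1-e^{-\rho}\le\rho$,
\begin{equation}\label{Length}
\int_0^1n(\theta)\,d\theta\le\sqrt{\bar\nu\rho}+\sqrt{\bar\nu}\,\rho,\qquad
\Psi(\bar w)-\Psi_{\min}=\int_0^1\theta n^2(\theta)\,d\theta\le2\bar\nu\rho .
\end{equation}
The claim on the Damped Newton Method follows, since $\frac12-\ln\frac32>\frac1{11}$.

Let $\lambda_k(\theta)=|\nabla\Psi(w_k)+\theta\tilde z|_{w_k}$. Then $\lambda_0(\theta_0)=0$. If $\lambda_k(\theta_k)\le\frac19$, then $\lambda_k(\theta)\le\frac19+\gamma=\frac14$ on $[\theta_{k+1},\theta_k]$. By \eqref{Newton}, it follows that $\lambda_{k+1}(\theta_{k+1})\le\frac19$ and that $\|w(\theta)-w_k\|_{w_k}\le\frac13$ on this interval. By \eqref{Dikin}, $n(\theta)\ge\frac23|\tilde z|_{w_k}$ there. Thus every iteration with $\theta_{k+1}>0$ contributes at least $\frac23\gamma>\frac1{11}$ to the first integral in \eqref{Length}. This proves the iteration bound.

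At the last iteration, the optimality condition for $h_k$ says that $z\in\cL^\perp$. By \eqref{Hom}, the distance from $z$ to $-\nabla\Psi(w_k)$ in the local norm of the dual barrier is $\|h_k\|_{w_k}\le\frac14$. Hence $z\in\inter\cK^*$, and \eqref{Perp} applies.
\end{proof}

By Lemma~\ref{lm-rho}(b), Theorem~\ref{th-Up} gives $O(1+\sqrt\nu\ln\frac{\sigma\nu}{\epsilon})$ iterations from any starting point when $\epsilon\le\nu$, with no centrality measure. By Lemma~\ref{lm-rho}(a), a start within a factor $e^d$ of $\cF_\epsilon$ needs $O(1+\sqrt{\nu d}+\sqrt\nu d)$ iterations, however small $\epsilon$ is.

\section{A Family of Difficult Cones}\label{sc-Cone}

We construct a chain in which neighbouring coordinates are joined by a link that is stiff in their difference and soft in their sum. Near the origin the two parts add up to an isotropic quadratic form, so the link is invisible there. The links become geometrically smaller along the chain. A parameter $\mu$ smooths those that are too small for the current scale of the barrier.

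\medskip\noindent{\bf One link.}
Let $T\ge2$ be real. Fix a smooth function $\psi:\R\to[0,1]$ that equals $1$ on $[2,3]$, vanishes outside $[1,4]$, and satisfies $|\psi'|\le2$. Define a convex function $\kappa$ by
\[
\kappa''(u)=\big[1-(1-T^{-1/4})\psi(u)\big]^{-4}-1,\qquad \kappa(u)=0\ \text{ for }u\le1 .
\]
Then $\kappa''$ vanishes outside $[1,4]$ and equals $T-1$ on $[2,3]$. Moreover,
\begin{equation}\label{kappa}
1\le1+\kappa''\le T,\qquad|\kappa'''|\le8(1+\kappa'')^{5/4}.
\end{equation}
For $\delta>0$ and $\mu\ge0$, put
\begin{gather*}
g_\delta(p,\mu)=\tfrac12p^2+\delta\lambda\,\kappa(p/\lambda),\qquad\lambda=\delta\,(1+\mu^2/\delta^4)^{1/3},\\
g_\delta^*(\eta,\mu)=\max_p\,[\eta p-g_\delta(p,\mu)].
\end{gather*}
Both functions are smooth, nonnegative, and strongly convex in the first argument. Since $\lambda\ge\delta$,
\begin{equation}\label{flat}
g_\delta(p,\mu)=g^*_\delta(p,\mu)=\tfrac12p^2\qquad\text{for all }p\le\delta,\ \mu\ge0 .
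\end{equation}
The next lemma is proved in the Appendix. Subscripts $p$ and $\mu$ denote partial derivatives.

\begin{lemma}\label{lm-Link}
Let $\phi$ be $g_\delta$ or $g_\delta^*$, let $\mu>0$, and put $m=m_\delta(\mu)\Def T\min\{\mu/\delta^2,(\mu/\delta^2)^{-1/3}\}$. Then
\begin{gather}
|\phi_\mu|+\mu|\phi_{\mu\mu}|\le Cm,\qquad \mu\,\phi_{p\mu}^2\le Cm\,\phi_{pp},\label{L1}\\
|D^3\phi[(\dot p,\mu\ell)]^3|\le C\mu\,(a+\sqrt m\,|\ell|)^2(a+T|\ell|)\label{L2}
\end{gather}
for all $\dot p,\ell\in\R$, where $a=|\dot p|\sqrt{\phi_{pp}/\mu}$.
\end{lemma}

\noindent{\bf The chain.}
Put $q=1+\frac13\kappa'(3)$, $\omega=\frac{q-1}{q+1}$, and $\delta_j=\omega^{j-1}$. Since $T-1\le\kappa'(3)\le2(T-1)$,
\begin{equation}\label{q}
\frac{T+5}3\le q+1\le\frac{4T}3,\qquad 1-\omega\ge\frac1T,\qquad\ln\frac1\omega\le\frac2{q-1}\le\frac{12}T .
\end{equation}
Summing two geometric series, we obtain the estimate that makes the barrier parameter independent of the length of the chain:
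\begin{equation}\label{Sum}
\sum_{j\ge1}m_{\delta_j}(\mu)\le\frac T{1-\omega^2}+\frac T{1-\omega^{2/3}}\le\frac52T^2\qquad\text{for all }\mu>0 .
\end{equation}

Let $v_1,\dots,v_{J+1}$ be orthonormal vectors in $\R^n$, and write $\xi_j=\la v_j,\xi\ra$. For $1\le j\le J$, the $j$th link is
\[
\varphi_j(\xi,\mu)=g_{\delta_j}\Big(\frac{\xi_j-\xi_{j+1}}{\sqrt2},\mu\Big)+g^*_{\delta_j}\Big(\frac{\xi_j+\xi_{j+1}}{\sqrt2},\mu\Big).
\]
For a set $I\subseteq\{1,\dots,J\}$ without consecutive elements and a radius $R>0$, define
\begin{align*}
f_I(\xi,\mu)&=\tfrac12\|\xi\|^2+\sum_{j\in I}\big[\varphi_j(\xi,\mu)-\tfrac12(\xi_j^2+\xi_{j+1}^2)\big],\\
K_I&=\{(\xi,\tau,r):\ r>0,\ \|\xi\|\le rR,\ \tau\ge rf_I(\xi/r,0)\}\cup\{(0,\tau,0):\tau\ge0\}.
\end{align*}
Complete the vectors $(v_j\pm v_{j+1})/\sqrt2$, $j\in I$, to an orthonormal basis. In this basis $f_I$ is separable, and each term is $g_{\delta_j}$, $g^*_{\delta_j}$, or half a square. So $f_I$ is nonnegative and strongly convex in $\xi$, and $K_I$ is a proper cone.

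\begin{lemma}\label{lm-Bar}
The cone $K_I$ has a regular barrier $F_I$ with parameter $C_0T^2$. It depends on the orthonormal system only through $v_j,v_{j+1}$ with $j\in I$, and it has the following properties.

\emph{(a)} $\nabla F_I(0,\tau_0,1)=(0,-1,\tau_0-C_0T^2)$, where $\tau_0>0$ depends only on $T$.

\emph{(b)} Let $I'\subseteq I$, and let $|\xi_j|,|\xi_{j+1}|<\frac12\omega^J$ for all $j\in I\setminus I'$. Then, near any point $(r\xi,\tau,r)$ with $r>0$, the cones $K_I$ and $K_{I'}$ coincide, and so do their barriers.
\end{lemma}
\begin{proof}
Write $f=f_I$. For a direction $\dot\xi$, put $a=(f_{\xi\xi}[\dot\xi]^2/\mu)^{1/2}$. We sum the inequalities of Lemma~\ref{lm-Link} over the separable terms, using \eqref{Sum} and the Cauchy--Schwarz inequality. For some $C_1\ge1$, this gives
\begin{equation}\label{Agg}
\begin{gathered}
|f_\mu|+\mu|f_{\mu\mu}|\le C_1T^2,\qquad|f_{\xi\mu}[\dot\xi]|\le CTa,\\
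|D^3f[(\dot\xi,\mu\ell)]^3|\le C\mu\,(a+T|\ell|)^3 .
\end{gathered}
\end{equation}
Let $M=2C_1T^2$. For $\tau>f(\xi,0)$, define
\[
B(\xi,\tau)=\max_{\beta>0}L(\xi,\tau,\beta),\qquad L(\xi,\tau,\beta)=\beta\,[f(\xi,1/\beta)-\tau]+M\ln\beta .
\]
With $\mu=1/\beta$, we have $L_\beta=f-\mu f_\mu+M\mu-\tau$. This expression tends to $f(\xi,0)-\tau<0$ as $\mu\to0$, and its derivative in $\mu$ is
\[
\hat M\Def M-\mu f_{\mu\mu}\in[\tfrac12M,\tfrac32M].
\]
Hence the maximizer is unique and nondegenerate, and it satisfies $\frac12M\mu\le\tau-f(\xi,0)$ and $\tau-f(\xi,0)\le\frac32M\mu$. At the maximizer, $B=f_\mu-M-M\ln\mu$. Thus $B\to\infty$ at the boundary of its domain.

Fix a direction $(\dot\xi,\dot\tau)$. Let $\dot\beta=-\beta\ell$ be the corresponding derivative of the maximizer, so that $\dot\mu=\mu\ell$. Differentiating the equation $L_\beta=0$, we get
\[
\dot\tau=f_\xi[\dot\xi]-\mu f_{\xi\mu}[\dot\xi]+\hat M\mu\ell .
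\]
By \eqref{Env}, the derivatives of $B$ in this direction are
\begin{align*}
DB&=\beta\,(f_\xi[\dot\xi]-\dot\tau)=f_{\xi\mu}[\dot\xi]-\hat M\ell,\\
D^2B&=L_{\xi\xi}[\dot\xi]^2-L_{\beta\beta}\dot\beta^2=a^2+\hat M\ell^2,\\
D^3B&=\mu^{-1}D^3f[(\dot\xi,\mu\ell)]^3-3\ell a^2-(2M-3\mu f_{\mu\mu})\,\ell^3 .
\end{align*}
Since $T^2\le\hat M\le CT^2$, the bounds \eqref{Agg} give
\[
|D^3B|\le C(D^2B)^{3/2},\qquad (DB)^2\le CT^2\,D^2B .
\]
Consequently, for suitable $C_2$ and $C_3$, the function
\[
C_2B(\xi,\tau)-\ln(R^2-\|\xi\|^2)
\]
is a $C_3T^2$-barrier for the set $\{(\xi,\tau):\|\xi\|\le R,\ \tau\ge f(\xi,0)\}$. We obtain $F_I$ from it by \eqref{Hull}, with $C_0=800C_3$.

By \eqref{flat}, $f$ and $f_\xi$ vanish at $\xi=0$ for all $\mu$. Hence $B_\xi(0,\tau)=0$ and $B(0,\tau)=-M\ln\tau+{\rm const}$. This gives the first two components in (a), with $\tau_0=400C_2M$. The third one follows from \eqref{Hom}.

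On the open set described in (b), both arguments of each link $j\in I\setminus I'$ are smaller than $\delta_j$. By \eqref{flat}, $f_I(\xi,\mu)=f_{I'}(\xi,\mu)$ there for all $\mu\ge0$. This proves (b).
\end{proof}

Let $I_1$ and $I_2$ be the sets of odd and even numbers in $\{1,\dots,J\}$. Put
\[
\xi^*=\sum_{j=1}^{J+1}\xi_j^*v_j,\qquad\xi_j^*=\tfrac3{\sqrt2}(q+1)\,\omega^{j-1},\qquad
\hat f(\xi)=f_{I_1}(\xi,0)+f_{I_2}(\xi,0)-2\xi_1^*\xi_1 .
\]

\begin{lemma}\label{lm-Chain}
If $|\xi_{J+1}|<\frac12\omega^J$, then $\hat f(\xi)-\hat f(\xi^*)>\frac14T^2e^{-24J/T}$.
\end{lemma}
\begin{proof}
Let $\xi_\perp$ be the component of $\xi$ orthogonal to all $v_j$. Then
\[
\hat f(\xi)=\tfrac12\xi_1^2-2\xi_1^*\xi_1+\sum_{j=1}^J\varphi_j(\xi,0)+\tfrac12\xi_{J+1}^2+\|\xi_\perp\|^2 .
\]
At $\xi^*$, the two arguments of the $j$th link are $3\delta_j$ and $3q\delta_j$. The derivative of $g_\delta(\cdot,0)$ at $3\delta$ is $3q\delta$, so the derivative of $g^*_\delta(\cdot,0)$ at $3q\delta$ is $3\delta$. Therefore
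\[
\nabla\varphi_j(\xi^*,0)=\xi_j^*v_j-\xi_{j+1}^*v_{j+1}.
\]
The sum telescopes, and $\nabla\hat f(\xi^*)=0$. Since $\hat f(\xi)-\frac12\xi_{J+1}^2$ is convex, we get
\[
\hat f(\xi)-\hat f(\xi^*)\ge\tfrac12(\xi_{J+1}^*-\xi_{J+1})^2 .
\]
By \eqref{q}, $\xi^*_{J+1}-\xi_{J+1}>T\omega^J/\sqrt2$ and $\omega^{2J}\ge e^{-24J/T}$.
\end{proof}

\section{Lower Complexity Bounds}\label{sc-Low}

A \emph{method} receives $A$, $b$, $c$, $\nu$, $\epsilon$ and the starting point. It has access to the cone only through the following \emph{barrier oracle}. One call submits a pair $(x,s)$. The oracle reports whether $x\in\inter K$ and, if so, returns the value and all derivatives of $F$ at $x$. It does the same for $K^*$ and $F_*$ at $s$. The queries and the output are arbitrary measurable functions of the input, the previous answers and a random seed. Computation between the calls is free.

\begin{theorem}\label{th-Low}
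There are absolute constants $\nu_0\ge2$ and $C_4\ge1$ with the following property. For every $\nu\ge\nu_0$ and every integer $N\ge0$, there are data $(A,b,c)$ and a random proper cone with a $\nu$-regular barrier such that:

\emph{(a)} problem \eqref{PD} is strictly feasible, and its central point $(x(1),s(1),y(1))$ is the same for all realizations of the cone;

\emph{(b)} any method that knows this point and makes at most $N$ calls returns, with probability at least $0.99$, a point $x$ that is either infeasible or satisfies
\[
\la c,x\ra-f^*>\nu\exp\Big\{-C_4\Big(1+\frac N{\sqrt\nu}\Big)\Big\}.
\]
\end{theorem}
\begin{proof}
\emph{The problem.} Let $\nu_0=4(2C_0+16)$, and define $T\ge2$ by $\nu=(2C_0+16)T^2$. Put $J=2N+1$ and $R=\|\xi^*\|+1$. Note that $R$ depends only on $T$ and $J$. Choose
\begin{equation}\label{dim}
n\ge J+400(4N+1)JR^2\omega^{-2J}.
\end{equation}
Let $v_1$ be the first coordinate vector. Let $v_2,\dots,v_{J+1}$ be a uniformly distributed orthonormal system in $v_1^\perp$. We take
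\[
K=K_{I_1}\times K_{I_2}\times\R_+,\qquad x=(\xi,\tau,r;\ \xi',\tau',r';\ \zeta),\qquad F=F_{I_1}+F_{I_2}-16T^2\ln\zeta .
\]
This barrier is $\nu$-regular. With $W=8T^2/\xi_1^*$, consider the problem
\begin{equation}\label{Hard}
\min_{x\in K}\{\tau+\tau'-2\xi_1^*\xi_1:\ \ \xi=\xi',\ \ r=r'=1,\ \ \zeta+\xi_1=W\}.
\end{equation}
Its data $(A,b,c)$ do not involve $v_2,\dots,v_{J+1}$.

The point $x^0=(0,\tau_0,1;\,0,\tau_0,1;\,W)$ is strictly feasible. By Lemma~\ref{lm-Bar}(a),
\[
c+\nabla F(x^0)=(-2\xi_1^*v_1,\ 0,\ \tau_0-C_0T^2;\ \ 0,\ 0,\ \tau_0-C_0T^2;\ \ -2\xi_1^*).
\]
This is a fixed linear combination of the rows of $A$. Hence $x^0=x(1)$, and (a) holds.

By \eqref{q}, $(\xi_1^*)^2\le8T^2$, so $\xi_1^*\le W$. Thus $\xi^*$ extends to a feasible point with objective value $\hat f(\xi^*)$. On the other hand, every feasible point has $\|\xi\|\le R$ and objective value at least $\hat f(\xi)$. In view of Lemma~\ref{lm-Chain}, it suffices to prove that, with probability at least $0.99$, the output has $\|\xi\|>R$ or $|\xi_{J+1}|<\frac12\omega^J$. Indeed,
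\[
\tfrac14T^2e^{-24J/T}\ge\tfrac14T^2e^{-12-48N/T},
\]
which is at least the bound in (b) for a suitable $C_4$.

\emph{A fictitious run.} Fix the seed of the method. Consider the run in which the $i$th call is answered with $I_l$ replaced by $I_l^i=I_l\cap[1,2i]$, for $l=1,2$. Let $k(1,i)=2i$ and $k(2,i)=2i+1$. The barrier $F_{I_l^i}$ depends only on the vectors $v_j$ with $j\le k(l,i)$. The omitted links involve only the vectors with $j>k(l,i)$. By induction, the $i$th query of this run depends only on $v_1,\dots,v_{2i-1}$, and the output depends only on $v_1,\dots,v_J$.

Both $F$ and $F_*$ are sums over the blocks, so the answer of the oracle is determined by the answers for the blocks. Fix $i$ and $l$, and put $k=k(l,i)$. Denote by $K',F'$ the truncated cone and barrier of the $l$th block, and by $K'',F''$ the true ones. Call a vector $\hat\xi$ \emph{quiet} if $|\la v_j,\hat\xi\ra|<\frac12\omega^J$ for all $j>k$.

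To the primal part and to the dual part of the query in this block we attach a \emph{test vector}. It has norm at most $R$ and depends only on $v_1,\dots,v_k$. We choose it so that the fictitious answer is the true one whenever the test vector is quiet.
\begin{itemize}
\item \emph{Primal query $(\xi,\tau,r)$.} If $r\le0$ or $\|\xi\|\ge rR$, the point is interior to neither cone, and we take the test vector $0$. Otherwise we take $\xi/r$ and apply Lemma~\ref{lm-Bar}(b).
\item \emph{Dual query $s\in\inter(K')^*$.} Let $(\xi,\tau,r)=-\nabla F'_*(s)$, and take $\xi/r$. If it is quiet, then $F''=F'$ near $(\xi,\tau,r)$. The map $-\nabla F'$ sends a neighbourhood of this point onto a neighbourhood of $s$. Hence $F''_*=F'_*$ near $s$.
\item \emph{Dual query $s\notin\inter(K')^*$.} Let $(\xi,\tau,r)$ be the lexicographically smallest minimizer of $\la s,\cdot\ra$ on the compact base $K'\cap\{\tau+r=1\}$. The minimal value is nonpositive. Take $\xi/r$ if $r>0$, and $0$ if $r=0$. If the test vector is quiet, then $(\xi,\tau,r)\in K''$, and so $s\notin\inter(K'')^*$.
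\end{itemize}
To the output we attach one more test vector, with $k=J$. It is the component $\xi$ of the output if $\|\xi\|\le R$, and $0$ otherwise.

\emph{Probability estimate.} Given $v_1,\dots,v_k$, each later vector $v_j$ is uniformly distributed on the unit sphere of a subspace of dimension $n-k\ge n-J$. By Chebyshev's inequality, a test vector $\hat\xi$ satisfies $|\la v_j,\hat\xi\ra|\ge\frac12\omega^J$ with probability at most $4R^2\omega^{-2J}/(n-J)$. There are at most $4N+1$ test vectors, and at most $J$ indices $j$ for each of them. By \eqref{dim}, all of them are quiet with probability at least $0.99$. In this event the true run coincides with the fictitious one, and its output has the required property. It remains to average over the seed.
\end{proof}

\begin{remark}
For a deterministic method, we can choose each $v_{k+1}$ orthogonal to all test vectors determined by $v_1,\dots,v_k$. Then $n=6N+3$ is enough. If each call may contain $Q$ pairs, Theorem~\ref{th-Low} remains valid with the second term in \eqref{dim} multiplied by $Q$. Thus parallel queries do not help in large dimension.
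\end{remark}

We now define $N(\nu,\rho)$ precisely. Consider all instances, of any dimension, with a $\nu$-regular barrier and with condition measure \eqref{rho} at most $\rho$. Let $N(\nu,\rho)$ be the least $N$ for which some method with at most $N$ calls solves each of them with probability at least $\frac12$. Here solving means returning a feasible triple with duality gap at most $\epsilon$.

\begin{theorem}\label{th-Main}
The inequalities \eqref{main} hold for all $\nu\ge\nu_0$ and $\rho\ge0$.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{th-Up}, with one extra call for computing $\bar w$. For the lower bound, note that a feasible triple with gap at most $\epsilon$ satisfies $\la c,x\ra-f^*\le\epsilon$.

\emph{Case $\rho\ge2C_4$.} Take the problems of Theorem~\ref{th-Low} with $N=\lfloor\sqrt\nu\rho/(2C_4)\rfloor$. Let $(\tilde x,\tilde s)=(x(1),s(1))$ and $\epsilon=\nu e^{-\rho}$. Then $\sigma=1$, and the condition measure is at most $\rho$ by Lemma~\ref{lm-rho}(b). Since $C_4(1+N/\sqrt\nu)\le\rho$, every method with $N$ calls fails on some realization with probability at least $0.99$. Hence
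\[
N(\nu,\rho)>\frac{\sqrt\nu\,\rho}{2C_4}\ge\frac{\sqrt\nu\,(\sqrt\rho+\rho)}{4C_4}.
\]

\emph{Case $\rho<2C_4$.} Here $\rho\le\sqrt{2C_4\rho}$, so it suffices to prove $N(\nu,\rho)\ge C^{-1}\sqrt{\nu\rho}-1$. Put
\[
\alpha=\tfrac12e^{-2C_4},\qquad\nu'=\tfrac12\alpha\nu\rho\le\tfrac12\nu,\qquad\nu''=\nu-\nu'\ge1 .
\]
If $\nu'<\nu_0$, then $\nu\rho\le C$ and the claim is trivial. Otherwise, take the problems of Theorem~\ref{th-Low} with parameter $\nu'$ and $N=\lfloor\sqrt{\nu'}\rfloor$. They cannot be solved in $N$ calls to accuracy $\epsilon=2\alpha\nu'$.

Append a variable $x_0\ge0$ with barrier $-\nu''\ln x_0$, zero cost, and the constraint $x_0=1$. The barrier parameter becomes $\nu$. The new block is known explicitly, so $N$ calls are still insufficient. The new dual slack $s_0\ge0$ can be chosen freely, and it adds $s_0$ to the gap. Take the starting point
\[
\tilde x=(x(1),\,1/\alpha),\qquad\tilde s=(s(1),\,\epsilon/(2\alpha)).
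\]
The pair \eqref{mix} of the original problem has gap $\alpha\nu'=\epsilon/2$. Extended by $x_0=1$ and $s_0=\epsilon/2$, it gives a point $(x,s,y)\in\cF_\epsilon$. The vector $z=\alpha^{-1}(s,x,1)$ satisfies $z\succeq\tilde z$, with equality in the two new coordinates. By \eqref{mix2},
\[
\la z,\bar w\ra\le\frac{2\nu'+1}\alpha+2\nu''\le\tfrac32\nu\rho+2\nu\le\bar\nu e^\rho .
\]
So the condition measure is at most $\rho$, and $N(\nu,\rho)>\sqrt{\nu'}=\sqrt{\alpha\nu\rho/2}$.
\end{proof}

The result also applies to the minimization of general self-concordant functions. If the initial residual in function value is $\Delta$, the Damped Newton Method needs $O(\Delta)$ steps to reach the region of quadratic convergence. The path-following scheme of \cite{DN} needs $O(\sqrt\Delta)$ steps up to a logarithmic factor, which involves the size of a level set. That factor cannot be dropped.

\begin{corollary}
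Consider the self-concordant functions with initial residual at most $\Delta$, given by their values and derivatives. In the worst case, any method needs $\Omega(\Delta)$ calls, as $\Delta\to\infty$, to find a point with Newton decrement below $1$.
\end{corollary}
\begin{proof}
Use problem \eqref{Aux} for the instances from the first case of Theorem~\ref{th-Main}, with $\nu=\nu_0$ and $\rho=\Delta/(4\nu_0+2)$. The affine space $\bar w+\cL$ is the same for all of them. By Theorem~\ref{th-Up}, the initial residual is at most $\Delta$. Given a point with decrement below $1$, one more call yields an element of $\cF_\epsilon$, by the output rule of \eqref{Method}.
\end{proof}

\section{Conclusion}\label{sc-Conc}

For a cone given by a barrier oracle, the cost of finding a feasible $\epsilon$-solution is $\Theta(1+\sqrt{\nu\rho}+\sqrt\nu\rho)$. A short-step scheme for the formulation of \cite{N26} attains this order for both hot and cold starts. Long steps, acceleration, higher derivatives, randomization and access to the dual barrier cannot improve it in the worst case.

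The lower bound concerns the given barrier, treated as a black box in large dimension. It does not exclude faster methods for particular cones, such as the nonnegative orthant or the semidefinite cone. It shows that such methods must use more than self-concordance and the value of $\nu$. We have not tried to optimize the constants. We also do not determine whether the estimate $O(\nu\rho)$ is sharp in $\nu$ for the Damped Newton Method itself.

\section{Appendix: Proof of Lemma \ref{lm-Link}}

We have $g_\delta(p,\mu)=\delta^2g_1(p/\delta,\mu/\delta^2)$, and the same identity holds for $g^*_\delta$. The inequalities of the lemma are invariant under this scaling, so we assume $\delta=1$.

\medskip\noindent{\bf The function $g=g_1$.}
Here $\lambda=(1+\mu^2)^{1/3}\ge1$. Let $\chi=\mu^2/(1+\mu^2)\le1$. From $\mu\lambda'=\frac23\chi\lambda$ and $\mu\chi'=2\chi(1-\chi)$ we get
\[
|\mu^i\lambda^{(i)}|\le C\chi\lambda,\qquad i=1,2,3 .
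\]
We also have
\[
T\chi\lambda=T\mu^2(1+\mu^2)^{-2/3}\le\mu m,\qquad\lambda^{3/4}\ge\mu^{1/2}.
\]
Put $u=p/\lambda$, $k=1+\kappa''(u)$ and $H=g_{pp}=1+\kappa''(u)/\lambda\ge1$. Then $k\le T$ and $k\le\lambda H$, so
\[
(k\chi)^2\le T\chi\lambda H\le\mu mH .
\]

Consider $P(p,\lambda)=\lambda\kappa(p/\lambda)$. Its derivative $P_\lambda=-\int_0^uv\kappa''(v)\,dv$ is at most $8T$ in absolute value. Its second partial derivatives are $\kappa''/\lambda$, $-u\kappa''/\lambda$ and $u^2\kappa''/\lambda$. They vanish unless $u\in[1,4]$, so they are bounded by $Ck/\lambda$. Differentiating once more and using \eqref{kappa}, we see that all third partial derivatives are bounded by $Ck^{5/4}/\lambda^2$. The chain rule now gives
\begin{align*}
\mu|g_\mu|+\mu^2|g_{\mu\mu}|&\le CT\chi\lambda\le C\mu m,\\
\mu|g_{p\mu}|&\le Ck\chi\le C\sqrt{\mu mH},\\
|g_{ppp}|&\le Ck^{5/4}\lambda^{-2}\le CH^{5/4}\lambda^{-3/4}\le CH^{3/2}\mu^{-1/2},\\
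\mu|g_{pp\mu}|&\le Ck^{5/4}\lambda^{-1}\le CT^{1/4}H,\\
\mu^2|g_{p\mu\mu}|&\le Ck^{5/4}\chi\le CT^{1/4}\sqrt{\mu mH},\\
\mu^3|g_{\mu\mu\mu}|&\le CT^{5/4}\chi\lambda\le CT^{1/4}\mu m .
\end{align*}
The first two lines are \eqref{L1}. The last four lines give
\[
|D^3g[(\dot p,\mu\ell)]^3|\le C\mu\,\big(a^3+Ta^2|\ell|+T\sqrt m\,a\ell^2+Tm|\ell|^3\big),
\]
and this implies \eqref{L2}.

\medskip\noindent{\bf The function $g^*=g_1^*$.}
At the point $\eta=g_p(p,\mu)$ we have
\[
g^*_\mu=-g_\mu,\qquad g^*_{\eta\eta}=\frac1H,\qquad g^*_{\eta\mu}=-\frac{g_{p\mu}}H,\qquad g^*_{\mu\mu}=-g_{\mu\mu}+\frac{g_{p\mu}^2}H .
\]
So \eqref{L1} for $g^*$ follows from \eqref{L1} for $g$. Next, apply \eqref{Env} to the function $\eta p-g(p,\mu)$. This gives
\[
D^3g^*[(\dot\eta,\mu\ell)]^3=-D^3g[(\dot p,\mu\ell)]^3,\qquad\dot p=(\dot\eta-\mu\ell\,g_{p\mu})/H .
\]
Let $a^*=|\dot\eta|/\sqrt{\mu H}$ be the quantity $a$ for $g^*$. By \eqref{L1},
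\[
a=|\dot p|\sqrt{H/\mu}\le a^*+C\sqrt m\,|\ell| .
\]
Since $\sqrt m\le T$, inequality \eqref{L2} for $g$ implies \eqref{L2} for $g^*$. \qed

\begin{thebibliography}{99}\small
\bibitem{ABGJ} X.~Allamigeon, P.~Benchimol, S.~Gaubert, M.~Joswig. Log-barrier interior point methods are not strongly polynomial. \emph{SIAM J. Appl. Algebra Geom.} 2 (2018).
\bibitem{AGV} X.~Allamigeon, S.~Gaubert, N.~Vandame. No self-concordant barrier interior point method is strongly polynomial. \emph{STOC} (2022).
\bibitem{ASS} Y.~Arjevani, O.~Shamir, R.~Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Math. Program.} 178 (2019).
\bibitem{CDHS} Y.~Carmon, J.~Duchi, O.~Hinder, A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.} 184 (2020).
\bibitem{CGJ} Y.~Chen, P.~Goulart, C.~Jones. A warmstarting technique for general conic optimization in interior point methods. arXiv:2512.00693 (2025).
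\bibitem{DTZ} A.~Deza, T.~Terlaky, Y.~Zinchenko. Central path curvature and iteration-complexity for redundant Klee--Minty cubes. In \emph{Advances in Applied Mathematics and Global Optimization}, Springer (2009).
\bibitem{DN} P.~Dvurechensky, Yu.~Nesterov. Improved global performance guarantees of second-order methods in convex minimization. arXiv:2408.11022 (2024).
\bibitem{NY} A.~Nemirovski, D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley (1983).
\bibitem{LN} Yu.~Nesterov. \emph{Lectures on Convex Optimization}. Springer (2018).
\bibitem{N26} Yu.~Nesterov. Theorem of alternative for extended homogeneous linear system and its application in conic optimization. arXiv:2603.21500 (2026).
\bibitem{NN} Yu.~Nesterov, A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM (1994).
\bibitem{NN08} Yu.~Nesterov, A.~Nemirovski. Primal central paths and Riemannian distances for convex sets. \emph{Found. Comput. Math.} 8 (2008).
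\bibitem{NT} Yu.~Nesterov, M.~Todd. On the Riemannian geometry defined by self-concordant barriers and interior-point methods. \emph{Found. Comput. Math.} 2 (2002).
\bibitem{NTY} Yu.~Nesterov, M.~Todd, Y.~Ye. Infeasible-start primal-dual methods and infeasibility detectors for nonlinear programming problems. \emph{Math. Program.} 84 (1999).
\bibitem{SAY} A.~Skajaa, E.~Andersen, Y.~Ye. Warmstarting the homogeneous and self-dual interior point method for linear and conic quadratic problems. \emph{Math. Program. Comput.} 5 (2013).
\bibitem{TY} M.~Todd, Y.~Ye. A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. \emph{Ann. Oper. Res.} 62 (1996).
\bibitem{WS} B.~Woodworth, N.~Srebro. Tight complexity bounds for optimizing composite objectives. \emph{NIPS} (2016).
\bibitem{YTM} Y.~Ye, M.~Todd, S.~Mizuno. An $O(\sqrt nL)$-iteration homogeneous and self-dual linear programming algorithm. \emph{Math. Oper. Res.} 19 (1994).
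\bibitem{YW} E.~A.~Y{\i}ld{\i}r{\i}m, S.~Wright. Warm-start strategies in interior-point methods for linear programming. \emph{SIAM J. Optim.} 12 (2002).
\bibitem{ZLY} M.~Zong, Y.~T.~Lee, M.-C.~Yue. Short-step methods are not strongly polynomial-time. arXiv:2201.02768 (2022).
\end{thebibliography}

\end{document}
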